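\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bu}{\mathbf u}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\bf Sharp local well-posedness of MHD contact discontinuities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the free boundary problem for contact discontinuities in ideal compressible magnetohydrodynamics (MHD) of a polytropic gas is locally well-posed in the sense of Hadamard in $H^s$ for every real $s>d/2+1$, in dimensions $d=2,3$. For $d/2<s\le d/2+1$ it is ill-posed. We assume neither the Rayleigh--Taylor sign condition nor anything about the sign or size of the density jump. We also prove a pointwise continuation criterion, and uniqueness and $L^2$ stability for solutions that are only piecewise Lipschitz. Existence was known for $d=2$ and $s\ge 29/2$ under the sign condition ({\sc Morando, Trakhinin, Trebeschi}), and for $d=2,3$ and integer $s\geq4$ without it ({\sc Wang, Xin}). The proof rests on two trace estimates derived from the linearized conservation of cross-helicity.
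\end{abstract}

\section{Introduction}

\subsection{The free boundary problem}

Let $d\in\{2,3\}$, $D=\R\times\T^{d-1}$ and $x=(x_1,x')\in D$. Where the flow is smooth, the equations of ideal compressible MHD are
\begin{equation}\label{mhd}
\begin{gathered}
\frac1{\gamma p}D_tp+\dv v=0,\qquad \rho D_tv+\nabla\Bigl(p+\frac{|H|^2}2\Bigr)-H\cdot\nabla H=0,\\
D_tH-H\cdot\nabla v+H\dv v=0,\qquad D_tS=0,\qquad \dv H=0 .
\end{gathered}
\end{equation}
Here $D_t=\partial_t+v\cdot\nabla$, the velocity $v$ and the magnetic field $H$ take values in $\R^d$, $p$ is the pressure and $S$ is the entropy. The density obeys the polytropic law $\rho=Ap^{1/\gamma}e^{-S/\gamma}$ with $A>0$, $\gamma>1$. We write $W=(p,v,H)$ and $U=(W,S)$.

Let $\Gamma(t)=\{x_1=\varphi(t,x')\}$, $\Omega^\pm(t)=\{\pm(x_1-\varphi)>0\}$, $N=(1,-\nabla'\varphi)$ and $H_N=H\cdot N$. A \emph{contact discontinuity} is a solution of \eqref{mhd} in $\Omega^\pm(t)$ such that
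\begin{equation}\label{bc}
[W]=0,\qquad \partial_t\varphi=v\cdot N,\qquad H_N\neq0\qquad\text{on }\Gamma(t),
\end{equation}
where $[\,\cdot\,]$ is the jump across $\Gamma(t)$. The entropy and the density may jump.

We fix constant states $\bar U^\pm=(\bar p,0,\bar H,\bar S^\pm)$, $\bar p>0$, at $x_1=\pm\infty$. Conservation of magnetic flux gives $\int H_N\,dx'=\bar H_1$, so $\bar H_1$ cannot vanish. By the symmetry $H\to-H$ we assume throughout that $\bar H_1>0$ and $H_N>0$.

\subsection{Reduction to fixed domains and admissible data}

A \emph{state} is a pair $\bu=(U,\varphi)$ at one time. Put $D^\pm=\{\pm x_1>0\}$ and
\[
\Theta(x)=(x_1+\chi(x_1)\varphi(x'),x'),
\]
where $\chi\in C_c^\infty(\R)$ equals $1$ near $0$. In each argument $\chi$ is fixed so that $\|\chi'\|_{L^\infty}\|\varphi\|_{L^\infty}\le1/2$ for all fronts involved, and constants may depend on it. We identify $\bu$ with $(U\circ\Theta-\bar U^\pm,\varphi)$ and write $\|\cdot\|_s$ for the norm of
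\[
X^s=H^s(D^+)\times H^s(D^-)\times H^s(\T^{d-1}).
\]
For $s>d/2+1$, composition and inversion of $H^s$ diffeomorphisms are continuous in $H^s$ \cite{IKT}. Thus $\bu\in X^s$ means that $U-\bar U^\pm\in H^s(\Omega^\pm)$ and $\varphi\in H^s$, and the topology does not depend on $\chi$.

Let $W^{(k)}$ be the expression in $U$ and its spatial derivatives which is obtained from $D_t^kW$ by using \eqref{mhd}.

\begin{definition}
For $s>d/2+1$, the set $\cM^s$ consists of the states $\bu\in X^s$ with $\inf p>0$, $\dv H=0$ in $\Omega^\pm$, $H_N>0$ on $\Gamma$, and
\[
[W^{(k)}]=0\qquad\text{for all integers }0\le k<s-1/2 .
\]
We put $|\bu|_s=\|\bu\|_s$ and $\dist_s(\bu,\tilde\bu)=\|\bu-\tilde\bu\|_s$. If $s=k+1/2$ with $k$ an integer, we also impose the borderline compatibility condition
\[
\mathcal F(\bu):=W^{(k)}\circ\Theta\in H^{1/2}(D),
\]
and add the $H^{1/2}(D)$ norms of $\mathcal F(\bu)$ and $\mathcal F(\bu)-\mathcal F(\tilde\bu)$ to $|\bu|_s$ and $\dist_s$ respectively. Finally, $\cM^\infty=\bigcap_s\cM^s$.
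\end{definition}

Our estimates depend on the pointwise quantities
\[
\cK_\beta(\bu)=\sum_\pm\|U\|_{W^{1,\infty}(\Omega^\pm)}+\|1/p\|_{L^\infty}+\|1/H_N\|_{L^\infty(\Gamma)}+\|\varphi\|_{C^{1,\beta}},\qquad 0\le\beta<1,
\]
where $C^{1,0}$ stands for $W^{1,\infty}$. A \emph{Lipschitz solution} on $[0,T]$ is a pair $\bu\in L^\infty(0,T;X^0)$ which solves \eqref{mhd}, \eqref{bc} almost everywhere, with $\varphi$ Lipschitz, $U$ Lipschitz on each side, $p>0$, $H_N>0$ and $\sup_t\cK_0(\bu(t))<\infty$. It is \emph{$m$-regular} if $\bu\in L^\infty(0,T;X^m)$, and \emph{smooth} if it is $m$-regular for all $m$.

\subsection{Main results and discussion}

\begin{theorem}\label{t1}
Let $d\in\{2,3\}$, let $s>d/2+1$ be real, and let $\bu_0\in\cM^s$.
\begin{enumerate}
\item[(i)] Problem \eqref{mhd}, \eqref{bc} with data $\bu_0$ has a unique maximal solution $\bu\in C([0,T^*);\cM^s)$. If $|\bu_0|_s+\cK_0(\bu_0)\le M$, then $T^*>T(M)>0$ and $|\bu(t)|_s\le C(M)$ on $[0,T(M)]$.
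\item[(ii)] If $\bu_{0,n}\to\bu_0$ in $\cM^s$ and $T<T^*$, then the corresponding solutions exist on $[0,T]$ for large $n$ and converge to $\bu$ in $C([0,T];\cM^s)$.
\item[(iii)] If $T^*<\infty$, then for every $\beta\in(1/2,1)$
\[
\limsup_{t\to T^*}\Bigl(\sum_\pm\|\nabla U(t)\|_{L^\infty(\Omega^\pm(t))}+\|\nabla'\varphi(t)\|_{C^\beta}\Bigr)=\infty .
\]
\end{enumerate}
\end{theorem}

Uniqueness holds in a much larger class.

\begin{theorem}\label{t2}
Let $\bu,\tilde\bu$ be Lipschitz solutions on $[0,T]$ with $\cK_0(\bu(t)),\cK_0(\tilde\bu(t))\le K$. Then
\[
\|\bu(t)-\tilde\bu(t)\|_0\le C(K,T)\,\|\bu(0)-\tilde\bu(0)\|_0,\qquad 0\le t\le T .
\]
\end{theorem}

The range of $s$ in Theorem \ref{t1} is sharp.

\begin{theorem}\label{t3}
Let $d/2<s\le d/2+1$. There are $\bu_0\in\cM^\infty$, times $t_n\to0$ and smooth solutions $\bu_n$ on $[0,t_n]$, with flat front, such that $\|\bu_n(0)-\bu_0\|_s\to0$ and $\|\bu_n(t_n)\|_s\to\infty$.
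\end{theorem}

The first existence theorem for this problem is due to Morando, Trakhinin and Trebeschi \cite{MTT}, who built on their linear analysis \cite{MTT15}. For $d=2$ and data in $H^{m+17/2}$, $m\ge6$, satisfying the Rayleigh--Taylor condition $[\partial p/\partial N]<0$, they obtained a solution in $H^m$ by Nash--Moser iteration. Trakhinin and Wang \cite{TW} treated the problem with surface tension. The closest result to ours, and the best one known to us, is that of Wang and Xin \cite{WX}. They removed the sign condition and the loss of derivatives, and proved existence and uniqueness in $L^\infty_tH^m$ for $d=2,3$ and integers $m\ge4$.

Theorem \ref{t1} lowers the regularity to $s>2$ in the plane and to $s>5/2$ in space. This is the range of the classical theory for flows without a discontinuity. The theorem also adds continuity in time, continuous dependence and a pointwise continuation criterion. We use \cite{WX} to know that regular data have a regular solution for \emph{some} positive time. All the quantitative estimates are proved here.

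Two difficulties appear at this regularity. First, between the fronts of two solutions the densities differ by a quantity of order one. In the equation for the difference this acts as a source concentrated on a surface. The usual integration by parts in time needs a bound on $D_t^2v$, which is not available. We argue by duality instead, with a density that varies monotonically along the field lines between the two fronts.

Second, the curvature of the front may be unbounded, so tangential derivatives commute with the equations only up to singular terms. We absorb these terms by a trace estimate on all surfaces near the front. It holds when the time frequency is much smaller than the tangential space frequency. The remaining frequencies are controlled by $D_t^mW$, which has no jump at all.

The identity behind both trace estimates is the secondary symmetrization that Trakhinin \cite{T05} introduced for current-vortex sheets. Its use in Section \ref{s2} resembles that of Rellich identities in transmission problems with monotone coefficients (see, e.g., \cite{MS}). The control of the front by Cauchy's formula and the trace inequality \eqref{trace} is an idea of \cite{WX}. Normal derivatives are recovered from transversality as in \cite{YM,MTT}, and our tangential derivatives are a variant of Alinhac's good unknown \cite{Al}.

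The passage to rough solutions follows the frequency envelope method, see \cite{ABITZ}. Ifrim, Pineau, Tataru and Taylor \cite{IPTT,IPTT2} used it, with one-sided mollifiers, to reach $s>d/2+1$ for incompressible free boundary problems, and (iii) is modelled on their criterion. Luo and Zhang \cite{LZ} proved Hadamard well-posedness for compressible liquids in three dimensions for $s>3$. The correction of compatibility conditions goes back to \cite{RM}.

Theorem \ref{t3} is deduced from known results for the incompressible Euler equations, using a region away from the front where $H=0$. We do not know whether $s$ can be lowered for nowhere vanishing fields; see \cite{Gi} for such a result for incompressible MHD without a front. Nor do we know whether the H\"older norm can be dropped from (iii).

The paper is organized as follows. Section \ref{s2} proves Theorem \ref{t2}, and Section \ref{s3} proves a tame estimate. In Section \ref{s4} we construct smooth approximate data and solutions. Section \ref{s5} completes the proof of Theorem \ref{t1}. Theorem \ref{t3} is proved in Appendix \ref{app}. A norm without subscript is the $L^2$ norm in the space variables.

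\section{The linear operator and the estimate for differences}\label{s2}

\subsection{Basic identities}

For $V=(P,u,h)$ let $LV=A_0D_tV+\sum_j\mathcal B_j(H)\partial_jV$ be the symmetric operator with $A_0=\mathrm{diag}(\nu,\rho I,I)$, $\nu=1/(\gamma p)$, and components
\begin{gather*}
L_1V=\nu D_tP+\dv u,\qquad L_2V=\rho D_tu+\nabla P+\textstyle\sum_jH_j\nabla h_j-H\cdot\nabla h,\\
L_3V=D_th-H\cdot\nabla u+H\dv u .
\end{gather*}
The first three equations in \eqref{mhd} say that $LW=0$. Put
\[
Q=P+H\cdot h,\qquad \hat h=h-\nu PH,\qquad \mathfrak e=\tfrac12A_0V\cdot V,\qquad \mathfrak m=\rho u\cdot\hat h .
\]
For arbitrary Lipschitz coefficients $\rho,p,v,H$, not related by any equation, direct computation gives
\begin{equation}\label{E}
LV\cdot V=\partial_t\mathfrak e+\dv\bigl(\mathfrak ev+Qu-(h\cdot u)H\bigr)-\tfrac12(D_t\rho)|u|^2+\mathcal R,
\end{equation}
\begin{equation}\label{S}
\begin{split}
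&L_2V\cdot\hat h+\rho u\cdot(L_3V-HL_1V)+Q\dv h\\
&\qquad=\partial_t\mathfrak m+\dv\bigl(\mathfrak mv+Qh-\mathfrak eH\bigr)-(D_t\rho)\,u\cdot\hat h+\tfrac12(H\cdot\nabla\rho)|u|^2+\mathcal R' .
\end{split}
\end{equation}
For \eqref{S} one uses that $L_3V-HL_1V=D_t\hat h-H\cdot\nabla u$ and $H\cdot(\nabla Q-H\cdot\nabla h)=H\cdot\nabla P$ up to terms of order zero. The remainders are $O(|\nabla_{t,x}(p,v,H)|\,|V|^2)$ and contain no derivative of $\rho$.

The boundary matrix $\mathcal B_N=\sum_j N_j\mathcal B_j$ is given by
\[
\mathcal B_NV=\bigl(u\cdot N,\ QN-H_Nh,\ (u\cdot N)H-H_Nu\bigr).
\]
Its last component is orthogonal to $N$. If $H_N\ne0$, then $\mathcal B_NV=0$ and $h\cdot N=0$ give successively $u=0$, $Q=0$, $h=0$ and $P=0$. Hence
\begin{equation}\label{nonchar}
A_0^{-1}\mathcal B_N\ \text{ is an automorphism of }\ \{V:\ h\cdot N=0\}.
\end{equation}

For a Lipschitz solution the field $B=p^{-1/\gamma}H$ satisfies $D_tB=B\cdot\nabla v$. So, if $\eta_t$ is the flow of $v$,
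\begin{equation}\label{cauchy}
[D_t,B\cdot\nabla]=0,\qquad B(t)\circ\eta_t=B(0)\cdot\nabla\eta_t .
\end{equation}
Integrating $\dv(H|f|^2)$ over $\Omega^+$ gives
\begin{equation}\label{trace}
\|f\|_{L^2(\Gamma)}^2\le C(\cK_0)\,\|f\|_{L^2(\Omega^+)}\|B\cdot\nabla f\|_{L^2(\Omega^+)} .
\end{equation}

\subsection{An intermediate density}

Let $\bu,\tilde\bu$ be as in Theorem \ref{t2}. In the rest of this section constants depend on $K$ and $T$. The function $V=W-\tilde W$ is Lipschitz on $[0,T]\times D$, and its magnetic component is divergence free in $D$. Put
\[
\psi=\varphi-\tilde\varphi,\qquad \ell=x_1-\varphi,\qquad\tilde\ell=x_1-\tilde\varphi,\qquad\Lambda=\{\ell\tilde\ell<0\}.
\]
Thus $\Lambda$ is the region between the fronts, and $|\ell|+|\tilde\ell|=|\psi|$ there.

Extend $S(0)|_{\Omega^\pm(0)}$ to bounded Lipschitz functions on $D$, and let $S^\pm$ be their transports by $v$. Put $\varsigma=S^\pm-\tilde S$ on $\tilde\Omega^\pm$. Since $W$ and $S^\pm$ are Lipschitz and $|\Theta-\tilde\Theta|=|\chi\psi|$, the norm $\|\bu-\tilde\bu\|_0$ is equivalent to
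\[
\mathcal D(t)=\|V(t)\|+\|\varsigma(t)\|+\|\psi(t)\| .
\]

Let $\rho^\pm=\rho(p,S^\pm)$ and $a=(\rho^+-\rho^-)/2$. For a large constant $R$, fixed below, we truncate $a$ by setting
\[
a_0=\sgn(a)\,\bigl(|a|-R(|V|+|\ell|+|\tilde\ell|)\bigr)_+ .
\]
This function is Lipschitz and has compact support. For $0<\eps<1$ define
\[
\rho_\eps=\frac{\rho^++\rho^-}2+(a-a_0)\,s_\eps(\ell)+a_0\,\sigma(\ell,\tilde\ell),\qquad
\sigma(\ell,\tilde\ell)=\frac{\ell+\tilde\ell}{|\ell|+|\tilde\ell|+\eps},
\]
where $s_\eps(\ell)=\max(-1,\min(1,\ell/\eps))$. Both $a_0$ and $a-a_0$ have the sign of $a$. So $\rho_\eps$ is a Lipschitz function with values between $\rho^-$ and $\rho^+$.

Let $L^\eps$, $A_0^\eps$, $\mathfrak e$, $\mathfrak m$ be formed with $(\rho_\eps,p,v,H)$. Fix $\theta>0$, independent of $\eps$ and $R$, such that $|\theta a\mathfrak m|\le\mathfrak e/2$. Put $\mathcal Y=\theta aH\cdot\nabla-D_t$.

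\begin{lemma}\label{lrho}
If $R$ is large enough, then with $C,c>0$ independent of $\eps$,
\[
\mathcal Y\rho_\eps\ge-C+c\,\frac{a_0^2\,1_\Lambda}{|\psi|+\eps}\qquad\text{a.e.}
\]
\end{lemma}

\begin{proof}
The boundary conditions and the Lipschitz bounds give
\begin{align*}
|D_t\ell|&\le C|\ell|,& H\cdot\nabla\ell&\ge K^{-1}-C|\ell|,\\
|D_t\tilde\ell|&\le C(|\tilde\ell|+|V|),& H\cdot\nabla\tilde\ell&\ge K^{-1}-C(|\tilde\ell|+|V|).
\end{align*}
Hence, with $C_1$ independent of $R$,
\[
\sgn(a)\,\mathcal Y\ell\ge\frac\theta K|a|-C_1|\ell|,\qquad
\sgn(a)\,\mathcal Y\tilde\ell\ge\frac\theta K|a|-C_1(|\tilde\ell|+|V|).
\]
Take $R=2C_1K/\theta$. Where $a_0\neq0$, both right-hand sides are at least $\theta|a_0|/(2K)$. Now
\[
\mathcal Y\rho_\eps=O(1)+(a-a_0)s_\eps'(\ell)\,\mathcal Y\ell+a_0\bigl(\sigma_\ell\,\mathcal Y\ell+\sigma_{\tilde\ell}\,\mathcal Y\tilde\ell\bigr).
\]
The second term is at least $-C$, because $s_\eps'\ge0$ and $|\ell|s_\eps'(\ell)\le1$. In the third term $\sigma_\ell,\sigma_{\tilde\ell}\ge0$ everywhere, and $\sigma_\ell+\sigma_{\tilde\ell}=2/(|\psi|+\eps)$ on $\Lambda$.
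\end{proof}

\subsection{The adjoint problem}

Fix $t_1\in(0,T]$. Let $Z=(\pi,z,b)\in C([0,t_1];L^2(D))$ solve
\begin{equation}\label{adj}
L^\eps Z=\bigl(0,\ -(D_t\rho_\eps)z,\ b\cdot\nabla v-b\dv v-z\cdot\nabla H\bigr),\qquad Z(t_1)=V(t_1).
\end{equation}
This is a symmetric hyperbolic system in $D$ with Lipschitz principal coefficients and bounded coefficients of order zero. Friedrichs' lemma gives the solution and justifies the integrated identities below. The last component of \eqref{adj} implies $\partial_t\dv b+\dv(v\dv b)=0$. Testing against functions transported by $v$, we find $\dv b=0$.

Apply \eqref{E} and \eqref{S} to $Z$. In \eqref{S} the terms containing $D_t\rho_\eps$ cancel. Since $a$ is Lipschitz, we obtain
\[
\frac d{dt}\int_D(\mathfrak e-\theta a\mathfrak m)\,dx=\frac12\int_D(\mathcal Y\rho_\eps)|z|^2dx+O(\|Z\|^2).
\]
Lemma \ref{lrho} and Gronwall's inequality, backwards from $t_1$, give uniformly in $\eps$
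\begin{equation}\label{adjest}
\sup_{[0,t_1]}\|Z\|^2+\int_0^{t_1}\!\!\int_\Lambda\frac{a_0^2|z|^2}{|\psi|+\eps}\,dx\,dt\le C\|V(t_1)\|^2 .
\end{equation}

\subsection{Proof of Theorem \ref{t2}}

Subtracting the equations for the two solutions, we get
\[
L^\eps V=\bigl(0,\ (\rho_\eps-\rho)D_tv-(\rho_\eps-\tilde\rho)\tilde D_t\tilde v,\ 0\bigr)+O(|V|).
\]
We have $|\rho_\eps-\rho|\le2|a_0|1_\Lambda+o(1)$, where $o(1)$ tends to zero in $L^2_{t,x}$ as $\eps\to0$. Also
\[
|\rho-\tilde\rho|\le C(|V|+|\varsigma|)+2|a|1_\Lambda,\qquad |a|\le|a_0|+R(|V|+|\psi|)\quad\text{on }\Lambda,
\]
and $\int_\Lambda\psi^2dx=\int|\psi|^3dx'\le C\|\psi\|^2$. Thus $L^\eps V=F+(0,f,0)+o(1)$, with $\|F(t)\|\le C\mathcal D(t)$ and $|f|\le C|a_0|1_\Lambda$.

By \eqref{adj}, the derivative of $\rho_\eps$ drops out of the identity
\[
\frac d{dt}\int_DA_0^\eps V\cdot Z\,dx=\int_DL^\eps V\cdot Z\,dx+O(\|V\|\|Z\|).
\]
We integrate it over $[0,t_1]$. For the term $f\cdot z$ we use the Cauchy--Schwarz inequality, \eqref{adjest} and $\int_\Lambda|\psi|\,dx=\|\psi\|^2$. Letting $\eps\to0$ gives
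\begin{equation}\label{Vest}
\|V(t_1)\|\le C\|V(0)\|+C\|\mathcal D\|_{L^2(0,t_1)} .
\end{equation}

On $\tilde\Omega^\pm$ we have $\tilde D_t\varsigma=(\tilde v-v)\cdot\nabla S^\pm$, so $\|\varsigma(t)\|\le C\mathcal D(0)+C\int_0^t\|V\|$.

To estimate $\psi$, put $\xi=\eta_t-\tilde\eta_t$. Then $\|\xi\|\le C\int_0^t\|V\|$, and by \eqref{cauchy}
\[
B(0)\cdot\nabla\xi=B(t)\circ\eta_t-\tilde B(t)\circ\tilde\eta_t+(\tilde B(0)-B(0))\cdot\nabla\tilde\eta_t .
\]
The right-hand side has norm at most $C(\|V(t)\|+\|\xi\|+\|V(0)\|)$. The flows are bi-Lipschitz and carry the fronts. Hence for $x\in\Gamma(0)$ the value of $|\psi(t)|$ at the point $\eta_t(x)'$ is at most $C(|\xi(x)|+|\psi(0,x')|)$. Applying \eqref{trace} to $\xi$ on $\Gamma(0)$, we find
\[
\|\psi(t)\|\le C\Bigl(\mathcal D(0)+\|V(t)\|+\int_0^t\|V\|\Bigr).
\]
With \eqref{Vest} this yields $\mathcal D(t)^2\le C\mathcal D(0)^2+C\int_0^t\mathcal D^2$. Gronwall's inequality completes the proof. \qed

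\section{Tame estimate}\label{s3}

\subsection{Statement and calculus inequalities}

\begin{theorem}\label{tame}
Let $m\ge5$ be an integer and $\beta\in(1/2,1)$. Let $\bu$ be a smooth solution with $\cK_\beta(\bu(t))\le K$. Then, with $C=C(K,m,\beta)$,
\[
1+\|\bu(t)\|_m\le Ce^{C(t-t_0)}\bigl(1+\|\bu(t_0)\|_m\bigr),\qquad t_0\le t .
\]
For an $m$-regular solution this holds for almost all $t_0\le t$.
\end{theorem}

We first treat smooth solutions, and take $t_0=0$ and $T\le1$. In this section $C$ depends only on $K,m,\beta$. Put
\[
E_k(t)=1+\sum_\pm\|U-\bar U^\pm\|_{H^k(\Omega^\pm(t))}+\|\varphi\|_{H^k},
\]
\[
\cE=\sup_{[0,T]}E_m,\qquad \cN=E_m(0)^{1/4}\cE^{3/4}+T^{1/4}\cE .
\]
By the chain rule and the Gagliardo--Nirenberg inequalities, $E_k$ is equivalent to $1+\|\bu\|_k$. Our aim is to prove that for small $T$
\begin{equation}\label{aim}
E_m(T)\le C\cN .
\end{equation}

For $1\le k\le m$ let $G_k$ be the sum of the products $\prod_{i=1}^n|\nabla^{1+k_i}U|$ with $1\le n\le m+1$, $k_i\ge0$ and $\sum k_i\le k-1$. The Gagliardo--Nirenberg inequalities for $\nabla U\in L^\infty\cap H^{k-1}$ hold in the Lipschitz domains $\Omega^\pm$ by Stein's extension theorem. They give $\|G_k\|\le CE_k$. Eliminating time derivatives by \eqref{mhd}, we have for $|\alpha|=k$
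\begin{equation}\label{G}
|\partial_{t,x}^\alpha U|+|L\partial^\alpha_{t,x}W|+|LD_t^kW|+|D_t\partial_x^\alpha S|\le CG_k .
\end{equation}

By $R_k$ we denote any finite sum of terms
\[
c(U^+,U^-,\nabla'\varphi)\prod_i\partial^{\alpha_i}\nabla'\varphi\,\prod_l\partial_x^{\kappa_l}U^\pm\Big|_\Gamma
\]
of the following kind. The function $c$ is smooth, the multi-indices are nonzero, and $\sum|\alpha_i|+\sum|\kappa_l|=k$. There are at least two factors besides $c$, and at least one of them is a derivative of $U$. Note that $\nabla'R_k=R_{k+1}$.

\begin{lemma}\label{lR}
For $3\le k\le m$ we have $\|R_k\|\le CE_k$.
\end{lemma}

\begin{proof}
We claim that each factor has $L^q(\T^{d-1})$ norm at most $CE_k^{2/q}$, where
\[
\frac1q=\frac{|\alpha|-1/2}{2k-3}\quad\text{for }\partial^\alpha\nabla'\varphi,\qquad
\frac1q=\frac{|\kappa|-1}{2k-3}\quad\text{for }\partial^\kappa U .
\]
For $\varphi$, interpolate the dyadic pieces of $\nabla'\varphi$ between $C^\beta$ and $H^{k-1}$. They can be summed because $\beta>1/2$; the case $q=2$ is trivial. For $U$, the case $|\kappa|=1$ is trivial. If $f=\partial^\kappa U$ and $1\le i=|\kappa|-1\le k-2$, then
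\[
\int_\Gamma|f|^q\,dx'\le q\,\|f\|^{q-1}_{L^{2(k-1)/i}(\Omega^\pm)}\|\partial_1f\|_{L^{2(k-1)/(i+1)}(\Omega^\pm)}\le CE_k^2
\]
by the Gagliardo--Nirenberg inequalities. Finally, the conditions on the factors imply that the numbers $1/q$ add up to at most $(k-3/2)/(2k-3)=1/2$. H\"older's inequality and $E_k\ge1$ finish the proof.
\end{proof}

\subsection{Estimation of material derivatives, the entropy and the front}

By \eqref{G}, Lemma \ref{lR} and $\partial_t\varphi=v\cdot N$, we have $\|\partial_t\varphi\|_{H^{m-1}}\le CE_m$ and $\|D_t\partial_x^\alpha U\|\le CE_m$ for $|\alpha|\le m-1$. Next, $[D_t^mW]=0$, since $D_t$ is tangent to the front. So no boundary term appears when \eqref{E} with $V=D_t^mW$ is integrated over $\Omega^+(t)\cup\Omega^-(t)$. These remarks and \eqref{G} give
\begin{equation}\label{easy}
E_{m-1}(T)+\|D_t^mW(T)\|+\|\nabla^mS(T)\|\le C(E_m(0)+T\cE).
\end{equation}

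Let $|\alpha|=m$. Differentiating $\partial_t\varphi=v\cdot N$ gives
\[
(\partial_t+v'\cdot\nabla')\partial^\alpha\varphi=\sum_{|\kappa|=m}c_\kappa(\nabla'\varphi)\cdot\partial_x^\kappa v^+\big|_\Gamma+R_m ,
\]
with polynomials $c_\kappa$. Define $\Xi_\kappa$ in $\Omega^+(t)$ by $D_t\Xi_\kappa=\partial_x^\kappa v$ and $\Xi_\kappa(0)=0$. Then $\|\Xi_\kappa\|\le CT\cE$. By \eqref{cauchy} and $D_tB=B\cdot\nabla v$,
\[
D_t(B\cdot\nabla\Xi_\kappa-\partial_x^\kappa B)=O(G_m).
\]
Hence $\|B\cdot\nabla\Xi_\kappa\|\le C\cE$, and \eqref{trace} gives $\|\Xi_\kappa\|_{L^2(\Gamma)}\le CT^{1/2}\cE$. The function $(\partial_t+v'\cdot\nabla')\nabla'\varphi$ is bounded. Therefore $(\partial_t+v'\cdot\nabla')(\partial^\alpha\varphi-\sum c_\kappa\cdot\Xi_\kappa|_\Gamma)$ has norm at most $C\cE$, and
\begin{equation}\label{front}
\|\varphi(T)\|_{H^m}\le C(E_m(0)+T^{1/2}\cE).
\end{equation}
It remains to estimate $\nabla^mW(T)$.

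\subsection{Tangential derivatives in local coordinates}

Fix $x_*\in\Gamma(0)$. After a Galilean transformation we may assume that $v(0,x_*)=0$. Let $\phi\in C_c^\infty(\R^{d-1})$ be even, with integral one. We introduce coordinates $y$ by
\[
x_1=y_1+\Psi(t,y),\qquad x'=y',\qquad\Psi(t,y)=\int\varphi(t,y'+y_1z)\phi(z)\,dz .
\]
The functions $\nabla'\varphi$ and $\partial_t\varphi=v\cdot N$ are bounded in $C^\beta_{x'}$, and $\partial_t^2\varphi=O(1)-\dv'(v'\partial_t\varphi)$. Moving one derivative onto the kernel gives, for $|y_1|\le1$,
\[
|\partial_1\Psi|\le C|y_1|^\beta,\qquad|\nabla_{t,y}\Psi|\le C,\qquad|\nabla^2_{t,y}\Psi|\le C\omega,\qquad\omega:=|y_1|^{\beta-1}.
\]
So the change of variables is bi-Lipschitz for small $|y_1|$. Since $\beta>1/2$, we have $\omega\in L^2(-1,1)$.

Until the end of Section \ref{ssmixed}, $\partial_0=\partial_t$ and $\partial_1,\dots,\partial_d$ are derivatives in the variables $(t,y)$, taken on each side of $y_1=0$. The symbol $\dv$ keeps its Eulerian meaning. We write
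\[
\nabla_x=\mathcal J\nabla_y,\qquad D_t=\partial_t+w\cdot\nabla_y,\qquad L=\sum_{\mu=0}^dA_\mu\partial_\mu .
\]
Since $w_1=0$ on $y_1=0$, the matrix $A_1$ is continuous across $y_1=0$ and equals $\mathcal B_N$ there.

Let $y_*=(0,x_*')$, let $\delta$ be small, and let $T\le\delta$. Let $\zeta(y)$ be a cutoff supported in $|y-y_*|\le\delta$ and equal to $1$ for $|y-y_*|\le\delta/2$. Constants that may depend on $\delta$ are written $C_\delta$. The coefficients $\mathbf c=(\rho,p,H,\mathcal J,w)$ satisfy
\begin{equation}\label{coef}
|\nabla_{t,y}\mathbf c|\le C\omega,\qquad|\mathbf c-\mathbf c_*|\le C\delta^\beta
\end{equation}
for $0\le t\le T$ and $|y-y_*|\le2\delta$. Here $\mathbf c_*$ denotes the one-sided values at $(0,y_*)$. Only $\rho_*$ depends on the side, and $w_*=0$.

Let $e_0,\dots,e_d$ be the standard basis of $\R_t\times\R^d_x$. Put $\tau_i=e_i+(\partial_i\Psi)e_1$ for $i\in\{0,2,\dots,d\}$. For a word $I=i_1\dots i_k$ in these indices define
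\[
W_I=(\nabla^k_{t,x}W)(\tau_{i_1},\dots,\tau_{i_k}).
\]
This is a combination of Eulerian derivatives whose coefficients contain only first derivatives of $\Psi$. Hence, for $|I|=k\in\{m-1,m\}$,
\begin{equation}\label{WI}
|LW_I|+|\dv H_I|+|\partial_iW_I-W_{Ii}|\le C\omega G_k,\qquad[W_I]=R_k .
\end{equation}
The last identity follows by differentiating $[W]=0$ along the front, using Fa\`a di Bruno's formula, and eliminating time derivatives by the equations. Since $|\nabla G_{m-1}|\le CG_m$, the trace inequality and \eqref{easy} give at time $T$
\begin{equation}\label{low}
\|\omega G_{m-1}\|_{L^2(|y_1|\le\delta)}\le C(E_{m-1}E_m)^{1/2},\qquad(E_{m-1}E_m)^{1/2}\,\cE\le C\cN^2 .
\end{equation}

For $0\le k\le m$ let $n_k$ be the maximum of $\|\zeta W_I(T)\|$ over the words of length $m$ with exactly $k$ zeros.

\subsection{Estimation of purely spatial tangential derivatives}

\begin{lemma}\label{key}
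If $\delta$ is small enough, then $n_0\le Cn_1+C_\delta\cN$.
\end{lemma}

\begin{proof}
Let $Ji$ be a word of length $m$ without zeros. Put $V=\zeta W_{Ji}$, $Y=\zeta W_{J0}$ and $g=C_\delta G_m$. Both $V$ and $Y$ are sums of terms $b\,\partial_lf$, where $l\ge2$, $f$ is an Eulerian derivative of $W$ of order $m-1$, and $|\nabla_{t,y}b|\le C_\delta\omega$. We have
\[
\partial_\mu(b\,\partial_lf)=\partial_l(b\,\partial_\mu f)+\partial_\mu b\,\partial_lf-\partial_lb\,\partial_\mu f .
\]
This and \eqref{WI} show that $V$ has the following properties:
\begin{gather}
|V|\le g,\qquad|LV|+|\dv(\zeta H_{Ji})|\le\omega g,\qquad\|[V](t)\|\le C\cE,\label{Ha}\\
\partial_\mu V=\partial_lf_\mu+O(\omega g),\qquad|f_\mu|\le g\qquad(0\le\mu\le d),\quad\text{for some }l\ge2 .\label{Hb}
\end{gather}
The same properties hold for $Y$. Moreover,
\begin{equation}\label{Hc}
\partial_tV=\partial_iY+O(\omega g).
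\end{equation}
We will often use that $\int_{|y_1|\le\delta}\omega\|g\|_{L^2_{y'}}dy_1\le C_\delta\cE$.

Replace $\mathbf c$ by $\mathbf c_*+\tilde\zeta(\mathbf c-\mathbf c_*)$, where $\tilde\zeta=1$ on the support of $\zeta$ and $\tilde\zeta=0$ for $|y-y_*|\ge2\delta$. Extend it as a constant in time for $t\le0$ and for $t\ge T$. Then \eqref{coef} holds everywhere, $A_1$ is still continuous, and \eqref{Ha} is unchanged. The identities \eqref{E} and \eqref{S} are algebraic up to derivatives of the coefficients, so they remain valid with errors $O(\omega|V|^2)$.

We use the commutator theorem of Coifman and Meyer \cite{CM}: a pseudodifferential operator $\mathcal P$ with symbol in $S^1_{1,0}$ satisfies $\|[\mathcal P,b]f\|_{L^2}\le C\|b\|_{W^{1,\infty}}\|f\|_{L^2}$. Suppose that $\Pi_\lambda$ are Fourier multipliers for which all the sums $\sum\pm\Pi_\lambda$ are bounded in $S^0_{1,0}$. Averaging over the signs gives
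\begin{equation}\label{CM}
\sum_\lambda\|[\Pi_\lambda,b]\partial_lf\|_{L^2}^2\le C\|b\|^2_{W^{1,\infty}}\|f\|_{L^2}^2 .
\end{equation}
We apply this at fixed $y_1$, in the variables $y'$ or $(t,y')$.

\medskip\emph{Step 1. A rough estimate for short times.}
Let $P_\lambda$, $\lambda=1,2,4,\dots$, be Littlewood--Paley multipliers in $y'$ with real even symbols and $\sum P_\lambda^2=1$. Integrating $\partial_1\|P_\lambda V\|^2_{L^2_{y'}}$ in $y_1$ and using \eqref{Hb}, we get
\begin{equation}\label{crude}
\sup_{y_1}\|P_\lambda V(t)\|_{L^2_{y'}}\le C_\delta\lambda^{1/2}\cE .
\end{equation}
By \eqref{Ha}, \eqref{Hb} and \eqref{CM}, $\|LP_\lambda V\|_{L^2_{y'}}\le C\omega\|g\|_{L^2_{y'}}$. Since $A_1$ is continuous, the boundary term in the energy identity for $P_\lambda V$ is bounded by $C\|[V]\|$ times the left side of \eqref{crude}. Hence $|\frac d{dt}\int A_0P_\lambda V\cdot P_\lambda V\,dy|\le C_\delta\lambda^{1/2}\cE^2$, and for $t,t'\in[0,T]$
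\begin{equation}\label{short}
\|P_\lambda V(t)\|\le C\|P_\lambda V(t')\|+C_\delta\lambda^{1/4}|t-t'|^{1/2}\cE .
\end{equation}
The same holds for $Y$.

\medskip\emph{Step 2. Localization to low time frequencies.}
Let $\vartheta$ be an even Schwartz function on $\R$ with integral one and Fourier transform supported in $[-1,1]$. Put $\vartheta_\lambda(t)=\eps\lambda\vartheta(\eps\lambda t)$. The number $\eps\in(0,1)$ will be chosen independently of $\delta$. Until then $C$ does not depend on $\eps$, while $C_\delta$ may. For $\lambda\ge2$ set
\[
\Pi_\lambda=\vartheta_\lambda*_tP_\lambda,\qquad Z=(P,u,h)=\Pi_\lambda(1_{[0,T]}V),\qquad\Sigma_\tau=\vartheta_\lambda(t-\tau)P_\lambda V(\tau)\quad(\tau=0,T).
\]
Then for all $t\in\R$
\[
LZ=F+A_0(\Sigma_0-\Sigma_T),\qquad F=\Pi_\lambda(1_{[0,T]}LV)-\sum_\mu[\Pi_\lambda,A_\mu](1_{[0,T]}\partial_\mu V).
\]
Write $L^qL^2$ for $L^q_{y_1}L^2_{t,y'}$, and put
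\begin{gather*}
z_\lambda=\|Z\|_{L^\infty L^2},\qquad r_\lambda=\bigl\||F|+|\dv h|+\omega|Z|\bigr\|_{L^1L^2}+\|[Z]\|_{L^2_{t,y'}},\\
e_\lambda(\tau)=\|P_\lambda V(\tau)\|+C_\delta\lambda^{-1/4}\cE .
\end{gather*}
The number $z_\lambda$ is finite by \eqref{crude}. By \eqref{Ha}, \eqref{Hb}, \eqref{CM} and Minkowski's inequality in $y_1$,
\begin{equation}\label{r}
\sum_\lambda r_\lambda^2\le C_\delta T\cE^2 .
\end{equation}
By \eqref{short},
\begin{equation}\label{Sig}
\iint|\Sigma_\tau||Z|\,dy\,dt\le Ce_\lambda(\tau)^2,\qquad\|\Sigma_\tau\|_{L^2L^2}\le C\lambda^{1/2}e_\lambda(\tau).
\end{equation}

\medskip\emph{Step 3. The trace estimate.} We claim that for small $\eps$ and $\delta$
\begin{equation}\label{side}
z_\lambda\le C\bigl(r_\lambda+e_\lambda(0)+e_\lambda(T)\bigr).
\end{equation}
Put $Q_*=P+H_*\cdot h$. Integrate \eqref{S} for $Z$ over all $t$ and $y'$, and over $y_1>\sigma>0$ or $y_1<\sigma<0$. By \eqref{coef}, the flux through $y_1=\sigma$ is
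\[
Q_*\,h\cdot N_*-(H_*\cdot N_*)\,\mathfrak e+O(\delta^\beta|Z|^2),
\]
where $N_*=N(0,x_*')$ and $H_*\cdot N_*\ge1/K$. The volume terms are at most $C(r_\lambda z_\lambda+e_\lambda(0)^2+e_\lambda(T)^2)$. So for small $\delta$
\begin{equation}\label{side1}
z_\lambda\le C\bigl(\|Q_*\|_{L^\infty L^2}+r_\lambda+e_\lambda(0)+e_\lambda(T)\bigr).
\end{equation}

We estimate $Q_*$ from an elliptic equation. Let $\nabla_*=\mathcal J_*\nabla_y$. On each side of $y_1=0$,
\[
\nabla_*Q_*+\bigl(H_*\nabla_*\cdot h-H_*\cdot\nabla_*h\bigr)=L_2Z+H_*\dv h-\rho_*\partial_tu+\sum_\mu b_\mu\partial_\mu Z,
\]
with $|b_\mu|\le C\delta^\beta$ and $|\partial_1b_1|\le C\omega$. Write $b_1\partial_1Z=\partial_1(b_1Z)-(\partial_1b_1)Z$, and read the equation in the sense of distributions across $y_1=0$. This adds a term $f^\Gamma\delta_{y_1=0}$ with $\|f^\Gamma\|_{L^2}\le C(r_\lambda+\delta^\beta z_\lambda)$. The bracket on the left is annihilated by $\nabla_*\cdot{}$. Hence
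\[
\nabla_*\cdot\nabla_*Q_*=\nabla_*\cdot\bigl(f^1+f^2+f^\infty+\partial_1(b_1Z)+f^\Gamma\delta_{y_1=0}\bigr),
\]
where
\[
\|f^1\|_{L^1L^2}\le Cr_\lambda,\quad\|f^2\|_{L^2L^2}\le C\lambda^{1/2}(e_\lambda(0)+e_\lambda(T)),\quad\|f^\infty\|_{L^\infty L^2}\le C(\eps+\delta^\beta)\lambda z_\lambda .
\]
Here $f^2$ comes from $\Sigma_0-\Sigma_T$, and $f^\infty=-\rho_*\partial_tu+\sum_{\mu\ne1}b_\mu\partial_\mu Z$ is estimated by the frequency support of $Z$.

The function $Q_*$ contains only frequencies $|\xi'|\sim\lambda$. For these, the quadratic polynomial $\xi_1\mapsto|\mathcal J_*\xi|^2$ has two conjugate roots, whose moduli and imaginary parts have size $\lambda$. So $(\nabla_*\cdot\nabla_*)^{-1}\nabla_*$ is a convolution in $y_1$ with a kernel bounded by $Ce^{-c\lambda|y_1|}$. The derivative of this kernel is a measure bounded by $C\delta_{y_1=0}+C\lambda e^{-c\lambda|y_1|}$. Plancherel's theorem and Young's inequality give
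\[
\|Q_*\|_{L^\infty L^2}\le C(\eps+\delta^\beta)z_\lambda+C\bigl(r_\lambda+e_\lambda(0)+e_\lambda(T)\bigr).
\]
We now fix $\eps$ small. Then \eqref{side1} implies \eqref{side} for all small $\delta$.

\medskip\emph{Step 4. The energy at time $T$.}
Integrate \eqref{E} for $Z$ over all $t$ and $y$. Let $A_0^*$ be the frozen value of $A_0$. By \eqref{coef} and \eqref{Sig}, the number $\mathcal I=\iint A_0^*\Sigma_T\cdot Z\,dy\,dt$ satisfies
\begin{equation}\label{I1}
|\mathcal I|\le C\bigl(\delta^\beta e_\lambda(T)^2+e_\lambda(0)^2+r_\lambda z_\lambda\bigr).
\end{equation}
On the other hand,
\[
\mathcal I=\int_0^T(\vartheta_\lambda*\vartheta_\lambda)(T-t)\,\Upsilon(t)\,dt,\qquad\Upsilon(t)=\int A_0^*P_\lambda V(T)\cdot P_\lambda V(t)\,dy .
\]
The kernel is even and has integral one. So there is a constant $\lambda_0\ge2$ such that its integral over $[0,T]$ is at least $1/4$ when $\lambda T\ge\lambda_0$. By \eqref{Hc} and \eqref{crude},
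\[
|\Upsilon'(t)|\le C\lambda\|P_\lambda V(T)\|\,\|P_\lambda Y(t)\|+C_\delta\lambda^{1/2}\cE^2 .
\]
Using \eqref{short} for $Y$, we conclude that for $\lambda T\ge\lambda_0$
\[
\mathcal I\ge c\|P_\lambda V(T)\|^2-C\|P_\lambda Y(T)\|^2-C_\delta\lambda^{-1/2}\cE^2 .
\]
Combine this with \eqref{I1} and \eqref{side}. For small $\delta$ we get
\[
\|P_\lambda V(T)\|^2\le C\bigl(\|P_\lambda V(0)\|^2+\|P_\lambda Y(T)\|^2+r_\lambda^2\bigr)+C_\delta\lambda^{-1/2}\cE^2 .
\]
We sum this over $\lambda\ge\lambda_0/T$, using \eqref{r}. For $\lambda<\lambda_0/T$ we use \eqref{short} with $t'=0$. The result is
\[
\|V(T)\|^2\le C\|V(0)\|^2+C\|Y(T)\|^2+C_\delta T^{1/2}\cE^2,
\]
which proves the lemma.
\end{proof}

\subsection{Estimation of mixed and normal derivatives}\label{ssmixed}

\begin{lemma}\label{convex}
For $1\le k\le m-1$ we have $n_k^2\le Cn_{k-1}n_{k+1}+C_\delta\cN^2$.
\end{lemma}

\begin{proof}
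We work at time $T$. Up to order, a word of length $m$ with $k$ zeros is $J0i$ with $i\ge2$. Put $f=\zeta W_{Ji}$ and $g=\zeta W_{J0}$. By \eqref{WI}, modulo $O(C_\delta\omega G_{m-1})$ we have
\[
\partial_tf=\partial_ig=\zeta W_{J0i},\qquad\partial_if=\zeta W_{Jii},\qquad\partial_tg=\zeta W_{J00},\qquad Lf=Lg=0 .
\]
For $j\ge1$,
\[
A_j\partial_jf\cdot\partial_ig-A_j\partial_if\cdot\partial_jg=\partial_j(A_jf\cdot\partial_ig)-\partial_i(A_jf\cdot\partial_jg)+O(\omega|f||\nabla_y g|).
\]
Sum over $j$, integrate, and use the symmetry of $A_j$ and \eqref{low}. We obtain
\[
\int A_0\partial_tf\cdot\partial_ig\,dy=\int A_0\partial_if\cdot\partial_tg\,dy+\int_{y_1=0}\bigl(A_1[f]\cdot\partial_ig^++A_1f^-\cdot\partial_i[g]\bigr)dy'+O(C_\delta\cN^2).
\]
The traces of $f$ and $g$ have $H^{1/2}$ norm at most $C_\delta E_m$. Their jumps have the form $\zeta R_{m-1}$. By Lemma \ref{lR} and interpolation, the jumps have $H^{1/2}$ norm at most $C_\delta(E_{m-1}E_m)^{1/2}$. Multiplication by $A_1|_{y_1=0}\in C^\beta$ is bounded on $H^{1/2}$. So the boundary integral is $O(C_\delta\cN^2)$ by \eqref{low}, and the lemma follows.
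\end{proof}

\begin{lemma}\label{normal}
If $\delta$ is small, then $|\nabla^m_{t,x}W|\le C\sum_{|I|=m}|W_I|+CG_{m-1}$ on the support of $\zeta$.
\end{lemma}

\begin{proof}
Let $\mathbf a$ be a list of $m-1$ vectors from the basis $\tau_0,e_1,\tau_2,\dots,\tau_d$. Put $V=(P,u,h)=\nabla^m_{t,x}W(e_1,\mathbf a)$. Apply $\nabla_{t,x}^{m-1}$ to $LW=0$ and $\dv H=0$, and contract with $\mathbf a$. This gives
\[
|\mathcal B_NV|+|h\cdot N|\le C\sum_i|\nabla^m_{t,x}W(\tau_i,\mathbf a)|+C\delta^\beta|V|+CG_{m-1}.
\]
By \eqref{nonchar}, the left side is at least $c|V|$. We conclude by induction on the number of arguments equal to $e_1$.
\end{proof}

\subsection{Proof of Theorem \ref{tame}}

Lemmas \ref{key} and \ref{convex} give by induction $n_k\le Cn_{k+1}+C_\delta\cN$ for $0\le k<m$. On the support of $\zeta$ we have $|\tau_0-(1,v)|\le C\delta^\beta$, because $v(0,x_*)=0$. Hence
\[
|W_{0\dots0}-D_t^mW|\le C\delta^\beta|\nabla^m_{t,x}W|+CG_{m-1}.
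\]
With Lemma \ref{normal} and \eqref{easy} this yields
\[
\|\zeta\nabla^m_{t,x}W(T)\|\le C\delta^\beta\|\zeta\nabla^m_{t,x}W(T)\|+C_\delta\cN .
\]
We fix $\delta=\delta(K,m,\beta)$ so that the first term on the right is absorbed.

If $T$ is small compared with $\delta$, finitely many choices of $x_*$ give sets $\{\zeta=1\}$ that cover a layer $|x_1-\varphi(T,x')|\le c\delta$. Outside this layer we apply \eqref{E} to $\partial_x^\alpha W$, $|\alpha|=m$, multiplied by a cutoff in $x_1-\varphi$ that vanishes near the front. By \eqref{G} this gives the bound $C(E_m(0)+T\cE)$. Together with \eqref{easy} and \eqref{front} we obtain \eqref{aim}.

The same estimate holds at all earlier times. So $\cE\le C\cN$, and hence $\cE\le CE_m(0)$ for $T\le T_0(K,m,\beta)$. Iteration proves the theorem for smooth solutions.

For an $m$-regular solution, the identities that contain derivatives of order $m+1$ hold in the sense of distributions. They were used in three ways.
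\begin{itemize}
\item Lemma \ref{key} applies energy identities only to $P_\lambda V$, $P_\lambda Y$ and $Z$. These are piecewise $H^1$ by \eqref{Hb}, since $\nabla^2_{t,y}\Psi$ is bounded when $m\ge5$. The jumps of $V$ and $Y$ are defined in $H^{-1}(\T^{d-1})$ and equal $\zeta R_m$.
\item In \eqref{easy} we replace $D_t^mW$ by a difference quotient of $D_t^{m-1}W$ along the flow. This is an $H^1$ function without jump. In Lagrangian variables the coefficients of $L$ are Lipschitz in $t$, and $D_t(LD_t^{m-1}W)=O(G_m)$. So the estimate is uniform, and it passes to the limit at almost all times.
\item The interior estimate and the transport equations for $\partial^\alpha S$, $\partial^\alpha\varphi$, $\Xi_\kappa$ and $B\cdot\nabla\Xi_\kappa$ are justified by Friedrichs' lemma. Near the front one uses the one-sided mollifiers of Section \ref{ssreg}.
\end{itemize}
This proves the last assertion of the theorem. \qed

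\section{Compatibility conditions and approximate solutions}\label{s4}

\subsection{Regularization of the initial data}\label{ssreg}

From now on $s>d/2+1$, and $m\ge s+2$ is a fixed integer.

\begin{lemma}\label{reg}
Let $\bu\in\cM^s$ and $|\bu|_s+\cK_0(\bu)\le M$. For $j\ge j_0(M)$ there are states $\bu^j\in\cM^\infty$ and numbers $c_j$ such that
\begin{equation}\label{env}
\|\bu^j-\bu\|_0\le C2^{-js}c_j,\qquad1+\|\bu^j\|_m\le C2^{j(m-s)}c_j,\qquad\sum_jc_j^2\le C,
\end{equation}
where $C=C(M)$, and $c_j\le2^{|i-j|/4}c_i$. Along a convergent sequence in $\cM^s$, the tails $\sum_{i\ge j}c_i^2$ tend to zero uniformly.
\end{lemma}

\begin{proof}
\emph{Step 1. Mollification.}
Apply a fixed linear extension operator to $(U\circ\Theta-\bar U^\pm)|_{D^\pm}$ and compose with $\Theta^{-1}$. This gives extensions $U^\pm\in\bar U^\pm+H^s(D)$ of $U|_{\Omega^\pm}$ which depend continuously on $\bu$. Nonlinear expressions in $U^\pm$ are used only near $\overline{\Omega^\pm}$, where the pressure is positive.

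Let $b_i$ be $2^{-i}$ plus the $H^s$ norms of the $i$th dyadic pieces of $U^\pm-\bar U^\pm$ and $\varphi$. If $s=k+1/2$, we add one more term. Put $f=W^{(k)}(U^+)-W^{(k)}(U^-)$. Near $\Gamma$ the function $1_{\Omega^+}f=W^{(k)}-W^{(k)}(U^-)$ belongs to $H^{1/2}$ and vanishes in $\Omega^-$. Its Gagliardo seminorm therefore bounds $\int_{\Omega^+}|f|^2/(x_1-\varphi)$ near $\Gamma$. For $i\ge j_0$ we add to $b_i$ the number
\[
2^{i/2}\|f\|_{L^2(2^{-i}<x_1-\varphi<2^{1-i})}.
\]
In all cases $(b_i)$ is bounded in $\ell^2$ by $C(M)$ and depends continuously on $\bu$. Choose $\theta\in(0,1/4)$ smaller than the distance from $s$ to $\frac12\mathbb Z\setminus\{s\}$, and put $c_j=\sum_i2^{-\theta|i-j|}b_i$. These numbers have the stated properties.

Let $\lambda=2^j$. We say that a family $f_\lambda$ belongs to $\cS(\sigma)$ if $\|f_\lambda\|_{H^r}\le C_r\lambda^{r-\sigma}c_j$ for all integers $r\ge0$. Take a kernel $\phi\in C_c^\infty(\{z_1>1+M|z'|\})$ with integral one and vanishing moments of orders $1,\dots,m$. Put
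\[
U_\lambda^\pm(x)=\int U^\pm(x\pm z/\lambda)\phi(z)\,dz .
\]
Let $\varphi_\lambda$ be a smooth truncation of $\varphi$ to frequencies $\lesssim\lambda$, and define $\Gamma_\lambda$, $\Omega^\pm_\lambda$, $N_\lambda$ accordingly. For $j\ge j_0$ we have $|\varphi_\lambda-\varphi|<1/\lambda$, and so $\dv H_\lambda^\pm=0$ in $\Omega_\lambda^\pm$. The differences $U^\pm_{2\lambda}-U^\pm_\lambda$ and $\varphi_{2\lambda}-\varphi_\lambda$ belong to $\cS(s)$. Summing them shows that the state $(U_\lambda^\pm,\varphi_\lambda)$ satisfies \eqref{env}. It remains to make it compatible.

We have
\begin{equation}\label{mod}
|\partial^\alpha U_\lambda^\pm|+|\partial^\alpha\varphi_\lambda|\le C_\alpha\lambda^{(|\alpha|-1)_+}.
\end{equation}
An element of $\cS(s)$ satisfies $|\partial^\alpha f_\lambda|\le C_\alpha\lambda^{|\alpha|+d/2-s}$. So adding it to $U^\pm_\lambda$ preserves \eqref{mod}, and for large $j_0$ also the lower bounds on $p$ and $H_N$. Each term of $W^{(k)}$ contains $k$ derivatives in total. Hence such an addition changes $W^{(k)}$ by an element of $\cS(s-k)$, and its trace on $\Gamma_\lambda$ by an element of $\cS(s-k-1/2)$.

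\medskip\emph{Step 2. The size of the defects.}
Let $g_k(\lambda)$ be the jump of $W^{(k)}(U_\lambda^\pm)$ across $\Gamma_\lambda$, as a function of $x'$. We claim that
\begin{equation}\label{defect}
g_k\in\cS(s-k-1/2)\qquad\text{for every }k\ge0 .
\end{equation}
By Step 1 the difference $g_k(2\lambda)-g_k(\lambda)$ belongs to this class. Indeed, moving the front contributes $\varphi_{2\lambda}-\varphi_\lambda$ times an average of $\partial_1W^{(k)}$, which is in $\cS(s-k)$ by \eqref{mod}.

To bound the $H^r$ norm of $g_k(\lambda)$ when $r+k+1/2>s$, sum the differences from $j_0$ to $j$. When $r+k+1/2<s$, sum them from $j$ to infinity, and use that $g_k(\lambda)\to[W^{(k)}]=0$. If $r+k+1/2=s$ and $r\ge1$, interpolate between these two cases.

There remains the case $r=0$, $s=k+1/2$. Let $f_\lambda=W^{(k)}(U_\lambda^+)-W^{(k)}(U_\lambda^-)$. Summing differences gives $\|f_\lambda-f\|\le C\lambda^{-1/2}c_j$ and $\|\nabla f_\lambda\|\le C\lambda^{1/2}c_j$ near $\Gamma$. Hence
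\[
\|g_k(\lambda)\|\le C\lambda^{1/2}\|f_\lambda\|_{L^2(1/\lambda<x_1-\varphi<2/\lambda)}+C\lambda^{-1/2}\|\partial_1f_\lambda\|\le Cc_j .
\]
This proves \eqref{defect}. By Step 1, it remains true after each correction in $\cS(s)$.

\medskip\emph{Step 3. The normal magnetic field.}
Let $g=[H_\lambda]\cdot N_\lambda\in\cS(s-1/2)$. The original field $H$ is Lipschitz and divergence free in $D$. The fields $H_\lambda^\pm-H$ are divergence free in $\Omega_\lambda^\pm$. Their norms there are at most $C\lambda^{-s}c_j$, since $|H^\pm-H|\le C|\varphi-\varphi_\lambda|$ between the two fronts. Now $g$ is the difference of their normal traces. So $g$ has mean zero and $\|g\|_{H^{-1/2}}\le C\lambda^{-s}c_j$.

With $\ell=x_1-\varphi_\lambda$ and $|D'|=(-\Delta')^{1/2}$, define in the variables $(\ell,x')$
\[
h_1=e^{-\ell|D'|}g,\qquad h'=-e^{-\ell|D'|}|D'|^{-1}\nabla'g .
\]
The field $(h_1+h'\cdot\nabla'\varphi_\lambda,\,h')$ is divergence free in $\Omega^+_\lambda$, has normal trace $g$, and belongs to $\cS(s)$. We subtract it from $H_\lambda^+$. Then $[H]\cdot N_\lambda=0$.

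\medskip\emph{Step 4. The compatibility conditions.}
Suppose that the current state satisfies $\dv H^\pm=0$, $[H]\cdot N_\lambda=0$ and $[W^{(i)}]=0$ for $i<k$. We first show that
\begin{equation}\label{Hk}
[H^{(k)}]\cdot N_\lambda=0 .
\end{equation}
Consider on each side the formal Taylor series in $t$ of the solution and of its flow $\eta^\pm$. On $\Gamma_\lambda$ we have $\eta^+-\eta^-=O(t^{k+1})$. The normals $\mathbf n^\pm=\operatorname{cof}(\nabla\eta^\pm)N_\lambda$ involve only tangential derivatives, so they also agree up to $O(t^{k+1})$. By Cauchy's formula, $(H^\pm\circ\eta^\pm)\cdot\mathbf n^\pm$ does not depend on $t$. Comparing the coefficients of $t^k$ gives \eqref{Hk}.

By \eqref{nonchar} and \eqref{Hk} there is a smooth function $r=(r^p,r^v,r^H)$ of $x'$ with
\[
(-A_0^{-1}\mathcal B_{N_\lambda})^kr=-[W^{(k)}],\qquad r^H\cdot N_\lambda=0,
\]
where the coefficients are taken from the upper side. Put $\psi(\ell)=\ell^{k+1}\chi(\mu\ell)/(k+1)!$, and add to $W^+$ the function
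\[
\bigl(\psi'(\ell)r^p,\ \ \psi'(\ell)r^v,\ \ \psi'(\ell)r^H-\psi(\ell)(\dv r^H)e_1\bigr).
\]
Its magnetic part is divergence free, and it equals $\ell^kr/k!+O(\ell^{k+1})$. The terms of order $k$ in $W^{(k)}$ are those of $(-A_0^{-1}\sum_j\mathcal B_j\partial_j)^kW$. So the correction makes $[W^{(k)}]=0$ and preserves the earlier conditions.

For $k<m$ take $\mu=\lambda$. By \eqref{defect}, the correction then belongs to $\cS(s)$. For $k\ge m$ its $H^k$ norm tends to zero as $\mu\to\infty$. We choose $\mu$ so that this norm is at most $2^{-k}\lambda^{-s}c_j$. The sum of all the corrections converges in every $H^r$ and gives a state $\bu^j\in\cM^\infty$ satisfying \eqref{env}.
\end{proof}

\subsection{Construction of smooth solutions}

We quote \cite[Theorem 2.1]{WX} in our notation. Consider the problem in the slab $(-1,1)\times\T^2$, with $v=0$ on the walls, and let $k\ge4$ be an integer. Assume the following.
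\begin{itemize}
\item The initial front is the image of $\{x_1=0\}$ under a diffeomorphism $\eta_0$ of the slab which preserves the walls and is $C^1$ across $x_1=0$. The map $\eta_0$ is of class $H^k$ on each half of the slab and on $\{x_1=0\}$.
\item The data are piecewise $H^k$, and $p$ and $\rho$ have positive lower bounds. The field $H$ is divergence free and transversal to the front and to the walls.
\item The compatibility conditions hold up to order $k-1$ on the front and on the walls.
\end{itemize}
Then there is a unique solution on some interval $[0,T]$. Its flow map $\eta$, starting from $\eta_0$, is bounded in the same spaces as $\eta_0$, and $W\circ\eta$ is bounded in piecewise $H^k$.

\begin{proposition}\label{smooth}
Every $\bu_0\in\cM^\infty$ generates a unique smooth solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\cK_\beta(\bu(t))$ is unbounded on $[0,T^*)$ for every $\beta\in(1/2,1)$.
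\end{proposition}

\begin{proof}
We first show that data in $\cM^k$, with $k\ge5$ an integer, have a $k$-regular solution for a short time. Take $R$ such that the front and the support of $\chi$ lie in $|x_1|<R$. Let $\chi_1(x_1)$ be a cutoff equal to $1$ on $|x_1|\le R+3$. Replace $U_0$ by $\bar U^\pm+\chi_1(U_0-\bar U^\pm)$, and subtract $(0,\chi_1'\nabla'(\Delta')^{-1}(H_{0,1}-\bar H_1))$ from the magnetic field. This restores $\dv H=0$, since $H_{0,1}-\bar H_1$ has mean zero on each plane $x_1=\mathrm{const}$.

The new data are constant near the walls of a slab $|x_1|<n$, with $n$ a large integer. After the scaling $(t,x)\to(t,x)/n$ the quoted theorem applies, with $\eta_0$ the rescaled $\Theta$. For $d=2$ we regard the data as independent of $x_3$, with $v_3=H_3=0$. Uniqueness preserves this symmetry and the period $1/n$. For a short time the front remains a graph, and the solution is $k$-regular in Eulerian variables.

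In the regions $\pm x_1>R+1$ we use instead the classical $H^k$ solutions of the Cauchy problem \cite{Maj} for extensions of $U_0|_{\pm x_1>R}$. By finite speed of propagation, the solutions agree in $R+1<|x_1|<R+2$ for a short time. Gluing them gives the required solution.

Now let $\bu_0\in\cM^\infty$, and let $T_k$ be the maximal time of existence of a $k$-regular solution. These solutions coincide by Theorem \ref{t2}. Suppose that $T_k<\infty$ and that $\cK_\beta$ is bounded on $[0,T_k)$. By Theorem \ref{tame}, $\bu(t)$ is bounded in $X^k$. As $t\to T_k$ it converges weakly in $X^k$ and strongly in $X^{k-1/4}$, so the limit belongs to $\cM^k$. Restarting from it contradicts maximality. Thus $\cK_\beta$ is unbounded on $[0,T_k)$ whenever $T_k<\infty$. Since $\cK_\beta$ is locally bounded on $[0,T_5)$, we get $T_k=T_5$ for all $k$.
\end{proof}

\section{Passage to the limit}\label{s5}

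\subsection{Convergence of the approximate solutions}

Fix $s_0\in(d/2+1,s)$ and $\beta\in(1/2,1)$ with $\beta<s_0-(d+1)/2$. Write $\cK=\cK_\beta$. By Sobolev embedding, if $\cK(\bu)\le K$ and $\|\bu-\tilde\bu\|_{s_0}$ is small enough, then
\begin{equation}\label{Kcont}
|\cK(\bu)-\cK(\tilde\bu)|\le C(K)\|\bu-\tilde\bu\|_{s_0}.
\end{equation}
Let $|\bu_0|_s+\cK_0(\bu_0)\le M$. Let $\bu^j(t)$ be the smooth solutions whose data are given by Lemma \ref{reg}. Interpolating in \eqref{env} and summing, we get $\|\bu^j(0)-\bu_0\|_{s_0}\le C(M)2^{-j(s-s_0)}$. After increasing $j_0(M)$ we may therefore assume that $|\cK(\bu^j(0))-\cK(\bu_0)|\le1/2$.

\begin{lemma}\label{conv}
Given $M$, $K$ and $T_1$, there is $j=j(M,K,T_1)$ with the following property. Suppose that $\bu^j$ exists on $[0,T]$, where $T\le T_1$, and that $\cK(\bu^j)\le K$ there. Then all the $\bu^i$ with $i\ge j$ exist on $[0,T]$ and satisfy $|\cK(\bu^i)-\cK(\bu^j)|\le1$. They converge to a solution $\bu\in C([0,T];\cM^s)$ with data $\bu_0$, and
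\begin{equation}\label{tail}
\sup_{[0,T]}\dist_s(\bu,\bu^i)^2\le C(M,K,T_1)\sum_{l\ge i}c_l^2 .
\end{equation}
\end{lemma}

\begin{proof}
Assume the first assertion for $\bu^j,\dots,\bu^i$. Initially $\cK(\bu^{i+1})\le K+1$. As long as $\cK(\bu^{i+1})\le K+2$, Theorems \ref{t2} and \ref{tame}, \eqref{env} and interpolation give
\begin{equation}\label{diff}
\|\bu^{l+1}-\bu^l\|_r\le C2^{l(r-s)}c_l,\qquad0\le r\le m,\quad j\le l\le i .
\end{equation}
Here $C=C(M,K,T_1)$ does not depend on $i$ or $j$. Hence $\|\bu^{i+1}-\bu^j\|_{s_0}\le C2^{-j(s-s_0)}$. For large $j$, \eqref{Kcont} gives $|\cK(\bu^{i+1})-\cK(\bu^j)|\le1$. By continuity and Proposition \ref{smooth}, $\bu^{i+1}$ exists and obeys this bound on all of $[0,T]$. So \eqref{diff} holds for all $l\ge j$.

By real interpolation between $X^0$ and $X^m$, \eqref{diff} implies
\[
\|\bu^{i'}-\bu^i\|_s^2\le C\sum_{i\le l<i'}c_l^2 .
\]
Thus $\bu^i$ converges in $C([0,T];X^s)$. The equations, the lower bounds and the jump conditions for $k<s-1/2$ pass to the limit.

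Let $s=k+1/2$. The product estimates in Sobolev spaces give
\[
\|\mathcal F(\bu)-\mathcal F(\tilde\bu)\|\le C\|\bu-\tilde\bu\|_k
\]
for states that are bounded in $X^s$ and have bounded $\cK$. Since $\mathcal F(\bu^l)$ has no jump, \eqref{diff} gives
\[
\|\mathcal F(\bu^l)\|_{H^1(D)}\le C(1+\|\bu^l\|_{k+1})\le C2^{l/2}c_l,\qquad\|\mathcal F(\bu^{l+1})-\mathcal F(\bu^l)\|\le C2^{-l/2}c_l .
\]
Real interpolation between $L^2(D)$ and $H^1(D)$ now proves the remaining part of \eqref{tail}.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}

(i) We have $\cK(\bu_0)\le K_1(M)$. Let $K=K_1+2$, and let $j=j(M,K,1)$ be given by Lemma \ref{conv}. As long as $t\le1$ and $\cK(\bu^j)\le K$, Theorem \ref{tame} gives $\|\bu^j\|_m\le C(M)$. The equations then give $\|\partial_t\bu^j\|_{s_0}\le C(M)$. By \eqref{Kcont} and Proposition \ref{smooth}, $\bu^j$ exists with $\cK(\bu^j)\le K$ for a time that depends only on $M$. Lemma \ref{conv} gives the solution and its bound. Uniqueness follows from Theorem \ref{t2}.

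(ii) The set $\bu([0,T])$ is compact in $\cM^s$. So it suffices to prove convergence on the interval found in (i), for a sequence of data with a common bound $M$, and then to iterate. Let $\bu_n^i$ be the approximate solutions for $\bu_{0,n}$. Let $\bar c_i$ be the supremum of $(\sum_{l\ge i}c_l^2)^{1/2}$ over all the data, including $\bu_0$. By Lemma \ref{reg}, $\bar c_i\to0$. Theorems \ref{t2} and \ref{tame} give
\[
\|\bu_n^i-\bu^i\|_0\le C\bigl(2^{-is}\bar c_i+\|\bu_{0,n}-\bu_0\|_0\bigr),\qquad\|\bu_n^i-\bu^i\|_m\le C2^{i(m-s)}\bar c_i .
\]
Interpolating as in Lemma \ref{conv}, we get $\limsup_n\sup_t\dist_s(\bu_n^i,\bu^i)\le C\bar c_i$. By \eqref{tail}, the same bound holds for $\limsup_n\sup_t\dist_s(\bu_n,\bu)$. Now let $i\to\infty$.

(iii) Suppose that $T^*<\infty$ and that the quantity in (iii) stays bounded. We may decrease $\beta$ so that it is as above. Along the flow, $\log p$ has a bounded derivative, $S$ is constant, and $|D_tH|\le C|H|$. So $p^{\pm1}$, $S$ and $H$ are bounded, and then so are $v$ and $\varphi$. On the front,
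\[
(\partial_t+v'\cdot\nabla')H_N=-H_N\dv'(v'|_\Gamma),
\]
so $1/H_N$ is bounded as well. Thus $\cK(\bu)\le K$ on $[0,T^*)$ for some $K$.

Take $j=j(M,K+2,T^*+1)$. As long as $t<T^*$ and $\cK(\bu^j)\le K+2$, Lemma \ref{conv} and uniqueness give $\cK(\bu^j)\le\cK(\bu)+1\le K+1$. By continuity and Proposition \ref{smooth}, $\bu^j$ extends beyond $T^*$ with $\cK(\bu^j)\le K+2$. By Lemma \ref{conv} so does $\bu$, which is a contradiction. \qed

\appendix
\section{Norm inflation: proof of Theorem \ref{t3}}\label{app}

We use two known facts about the Euler equations in $\R^d$.

(a) \emph{Let $d/2<s\le d/2+1$ and $\eps>0$. There is an $H^\infty$ solution $u$ of the incompressible Euler equations on an interval $[0,t_0]$, $t_0\le\eps$, with $\|u(0)\|_{\dot H^s}<\eps$ and $\|u(t_0)\|_{\dot H^s}>1/\eps$.}

For $s=d/2+1$ this is the local norm inflation of Bourgain and Li \cite{BL}; for $d=3$ see also \cite[Theorem 1.2]{KJ}. For $s<d/2+1$ it is proved in \cite{Luo} when $d=3$. When $d=2$ it follows from \cite[Theorem 1]{CMO} by the scaling $u\to\kappa u(\kappa t,x)$. By density and continuous dependence in high Sobolev norms, we may assume that $u(0)$ has compact support.

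(b) \emph{Consider the isentropic Euler equations with Mach number $\kappa$, that is, with pressure term $\kappa^{-2}\nabla p$. Take constant initial density and initial velocity $u(0)$. For small $\kappa$ there is a smooth solution on all of $[0,t_0]$, and its velocity $v^\kappa(t)$ converges to $u(t)$ as $\kappa\to0$.} See \cite{KM}, \cite[Chapter 2]{Maj} and also \cite{Yong}.

Choose $\bu_0$ with $\varphi_0=0$, $p=\bar p$, $v=0$ and $S=\bar S^\pm$. Let $H$ be smooth and divergence free, equal to $\bar H$ outside a small ball whose closure lies in $D^+$, and equal to zero on a smaller ball $\{|x-x_0|<3r\}$. Such a field is obtained by cutting off a vector potential of $\bar H$. Then $\bu_0\in\cM^\infty$. For a short time its solution has a flat front and is constant in $\{|x-x_0|<2r\}$.

Let $\lambda$ be large, and put $\kappa=\lambda^{d/2-s}$. Then $\kappa\to0$ as $\lambda\to\infty$, and $\kappa\lambda\ge1$. With $(p^\kappa,v^\kappa)$ from (b) and $p^\kappa(0)=\bar p$, the functions
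\[
p=p^\kappa(\kappa\lambda t,\lambda(x-x_0)),\qquad v=\kappa v^\kappa(\kappa\lambda t,\lambda(x-x_0)),\qquad H=0,\qquad S=\bar S^+
\]
solve \eqref{mhd} up to the time $t_1=t_0/(\kappa\lambda)\le\eps$. This scaling preserves the $\dot H^s$ norm of the velocity and multiplies its $L^2$ norm by $\lambda^{-s}$. By lower semicontinuity of the norm, for large $\lambda$
\[
\|v(0)\|_{H^s}\le C\eps,\qquad\|v(t_1)\|_{\dot H^s}>1/\eps .
\]
If $\eps$ is small and $\lambda$ is large, finite speed of propagation shows that this flow is constant outside $\{|x-x_0|<r\}$ up to time $t_1$. We can therefore insert it into the solution with data $\bu_0$. Taking $\eps=1/n$ proves the theorem. \qed

\end{document}
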